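\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ds}{{\rm d}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\ls}{\lambda^*}
\newcommand{\result}[2]{\medskip\noindent{\bf #1.} {\em #2}\medskip}

\title{Pulled fronts at saddle points of any order:\\ sharp bounds and universal convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study fronts that invade an unstable state in real or complex parabolic equations of arbitrary order with cubic damping. We prove that if the saddle point which sets the spreading speed $v^*$ has order $n$, the front lags behind $v^*t$ by $(1+1/n)\ln t/\ls$. This is a bound for every steep initial condition, and it is attained up to $O(1)$ for generic ones. No comparison principle is used, and no front solution is assumed to exist or to be stable. We also obtain the next term. For $n=2$ it is the $t^{-1/2}$ correction to position and phase predicted by Ebert, Spruijt and van Saarloos. We prove that it holds as a time average even for chaotic fronts, and pointwise for a single saddle point and a monotone nonlinearity. For $n\ge3$ its place is taken by a term $t^{-1/n}\ln t$ with an explicit coefficient. In the Extended Fisher-Kolmogorov equation at the onset of pattern formation, where $n=3$, we prove convergence to a unique front, with Bramson's coefficient $3/2$ replaced by $4/3$.
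\end{abstract}

\section{Introduction}

A front that moves into an unstable state is called pulled when its asymptotic speed is the linear spreading speed $v^*$, which is fixed by a saddle point $k^*=q^*+i\ls$ of the dispersion relation \cite{review}. Such fronts approach their asymptotic motion very slowly. For the Fisher-Kolmogorov equation, Bramson \cite{bramson} showed that the front lags behind $v^*t$ by $(3/2\ls)\ln t$. Ebert and van Saarloos \cite{evs} found by matched asymptotics that the next term is universal too, and Ebert, Spruijt and van Saarloos \cite{esvs} extended the calculation to pattern forming fronts. In integrated form, their prediction for the position $v^*t+X(t)$ and the phase $\Omega^*t+\Theta(t)$ is
\begin{equation}\label{old}
\ls X-i(q^*X+\Theta)=-\frac32\ln t+{\rm const}-\frac{3\sqrt\pi}{\ls\sqrt{Dt}}+\cdots,
\end{equation}
where $D$ is the complex diffusion constant at the saddle point. They argued that (\ref{old}) also governs incoherent fronts, see also \cite{storm}. The rigorous part of \cite{esvs} is an energy estimate, related to one of Collet and Eckmann \cite{ce}, which shows that fronts cannot outrun $v^*$.

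Much has been proved since. For the Fisher-Kolmogorov equation, the $t^{-1/2}$ term was established by Nolen, Roquejoffre and Ryzhik \cite{nrr}. The following term was found by Berestycki, Brunet and Derrida \cite{bbd} and proved by Graham \cite{graham}. Without a comparison principle, Avery and Scheel \cite{as} obtained the logarithmic term for an open set of initial data. They assume that $D>0$ and that a spectrally stable, uniformly translating front exists, which was verified in \cite{ag} for the Extended Fisher-Kolmogorov (EFK) equation with a small fourth order term. Selection of pushed pattern forming fronts was shown recently in \cite{acr}. For a review, see \cite{ahs}.

These works leave two questions open. First, does the last term in (\ref{old}) survive when the front is chaotic, so that there is no profile to expand about? Second, what happens when $D=0$ and this term diverges? The latter occurs in the EFK equation exactly where fronts begin to form patterns \cite{dvs}. It is the purpose of this paper to answer both questions with one rigorous analysis. For a saddle point of order $n$, the coefficient $3/2$ becomes $1+1/n$, and we compute the next correction for every $n$. We have not found the laws for $n\ge3$ in the literature, even as formal predictions. The combination $1+1/\alpha$ is known, with $1<\alpha<2$, for stable branching random walks \cite{lz}.

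We use three ideas from earlier work: the energy estimate of \cite{ce,esvs}, the replacement of the nonlinear region by an absorbing wall \cite{evs,hnrr}, and the exact sum rule of \cite{bbd}. What joins them here is an estimate showing that a localized damping term, however irregular in time, cannot slow down the decay of the field near a wall.

The paper is organized as follows. Section 2 gives the upper and lower bounds on the front position. Section 3 derives the next correction, first for incoherent and then for coherent fronts. Section 4 applies the results to the three equations discussed in \cite{esvs}. Two technical derivations are placed in appendices.

\section{The logarithmic delay as a sharp bound}

\subsection{The order of the saddle point}

We consider a real or complex field on the line which obeys
\begin{equation}\label{eq}
\partial_t\phi=\sum_{j=0}^{2M}a_j\partial_x^j\phi-g|\phi|^2\phi,\qquad (-1)^M\re a_{2M}<0,\quad \re g>0 .
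\end{equation}
The leading edge transformation $\phi=e^{ik^*\xi-i\Omega^*t}\psi(\xi,t)$, with $\xi=x-v^*t$, gives
\begin{equation}\label{psi}
\partial_t\psi=L(\partial_\xi)\psi-F,\qquad F=V\psi,\qquad V=g|\phi|^2=g\,e^{-2\ls\xi}|\psi|^2,
\end{equation}
where $L$ is a polynomial. Our only hypothesis is that real $v^*,\Omega^*,q^*$ and $\ls>0$ can be chosen so that
\begin{equation}\label{hyp}
L(\nu)=D\nu^n+O(\nu^{n+1}),\quad n\ge2,\ D\ne0,\qquad \re L(ik)<0\ \mbox{ for real }k\neq0 .
\end{equation}
We call $n$ the order of the saddle point. Real equations with a pair of saddle points are treated in Section \ref{pair}.

Since $\re D(ik)^n\le0$, none of the $n$ solutions of $D\varrho^n=1$ is imaginary. Let $\varrho_1,\dots,\varrho_r$ be those with positive real part. As all $n$ add up to zero, $1\le r<n$. We put
\begin{equation}
p=n-r,\quad \sigma_1=\sum_i\varrho_i,\quad \sigma_2=\sum_{i\le j}\varrho_i\varrho_j,\quad
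\beta=1+\frac1n,\quad X_0(t)=-\frac{\beta}{\ls}\ln t .
\end{equation}
One has $r=1$ if $n=2$, and also if $n=3$ and $D>0$.

An initial condition is called steep if $(1+e^{\lambda' x})|\phi(x,0)|$ is bounded for some $\lambda'>\ls$. We assume the same of its first $2M$ derivatives, which is no restriction after a shift of the time origin. Below, $C,c,\kappa$ are positive constants that may change from line to line, with $\kappa<1/n$. When a large time $T$ is fixed, $a\lesssim a'$ means $a\le C(\ln T)^Ca'$.

Two elementary bounds are needed. The first is that $\phi$ and its first $2M-1$ derivatives are bounded uniformly in $x$ and $t$ (cf.\ \cite{ms}). With $\rho=1/\cosh(x-x_0)$, G\aa rding's inequality gives
\[
\frac{\ds}{\ds t}\int\rho|\phi|^2\le C\int\rho|\phi|^2-2\re g\int\rho|\phi|^4,
\]
so the $L^2$ norm of $\phi$ on unit intervals stays bounded. The $L^1$ norm of the cubic term on unit intervals is then at most $C\sup|\phi|$. For $t\le1$ the Green's function maps this norm to the sup norm with a factor $Ct^{-1/2M}$. Duhamel's formula and Gronwall's inequality on unit time intervals now give the claim.

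The second is the estimate of \cite{esvs}: $\int|\psi|^2\ds\xi$ cannot increase, because $\re L(ik)\le0$ and $\re V\ge0$. Since $V$ is bounded, parabolic smoothing shows that $\psi$ is bounded. Thus
\begin{equation}\label{apriori}
|\psi|\le C\min(1,e^{\ls\xi}),\qquad |V|\le C\min(1,e^{-2\ls\xi}).
\end{equation}

\subsection{The leading edge in front of a wall}

Let $S(t)$ be the semigroup of $L(\partial_y)$ on $y>0$, with the boundary conditions $w=\dots=\partial_y^{M-1}w=0$ at $y=0$. For a fixed, sufficiently large $b\ge2M+2$ we use the norms
\[
\|w\|_-=\sup_{y>0}(1+y)^{-b}|w(y)|,\qquad \|f\|_+=\int_0^\infty(1+y)^b|f(y)|\,\ds y .
\]
Operators are measured from $\|\cdot\|_+$ to $\|\cdot\|_-$, and $\langle u,f\rangle=\int_0^\infty uf\,\ds y$. Appendix A shows that the kernel of $S(t)$ is at most $Ct^{-1/2}$ for $t\le1$, and that for $t\ge1$
\begin{gather}
S(t)=C_*t^{-\beta}\,h\,\langle h^\dagger,\cdot\,\rangle+t^{-\beta-1/n}S_2+O(t^{-\beta-2/n}),\qquad
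C_*=\frac{(-1)^r\sigma_1}{D\,p!\,r!\,\Gamma(-1/n)},\label{K2}\\
|S(t;y,z)|\le Ct^{-1-\kappa}\min\left\{(1+y)^{p-\kappa}(1+z)^b,\ (1+y)^b(1+z)^{r-\kappa}\right\}.\label{K3}
\end{gather}
Here $S_2$ is a bounded operator. Up to exponentially decaying terms, $h$ and $h^\dagger$ are monic polynomials of degree $p$ and $r$. In particular $\|S(t)\|\le K(t)\equiv C\min(t^{-1/2},t^{-\beta})$.

The following estimate shows that this decay survives any localized damping. The use of the sign of $\re V$ in it is the passivity argument of control theory \cite{dv}.

\result{Lemma}{Let $V(y,t)$ be bounded, with $\re V\ge0$ and $\int(1+y)^{2b}|V|\,\ds y\le\Lambda$, where $\Lambda\ge2$. Suppose that $\|w(t)\|_-$ is bounded on $[\tau,T]$ and that
\begin{equation}\label{volterra}
w(t)=w^0(t)-\int_\tau^tS(t-t')V(t')w(t')\,\ds t' .
\end{equation}
If $\|w^0(t)\|_-\le\varphi(t)\equiv\varphi_1+\varphi_2(1+t-\tau)^{-\mu}$, with $\varphi_1,\varphi_2\ge0$ and $0<\mu\le\beta$, then $\|w(t)\|_-\le C\Lambda^C\varphi(t)$. The constant $C$ depends only on $L$, $b$ and $\mu$.}

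To prove this, write $N(t)=\|w(t)\|_-$, and set $N=0$ outside $[\tau,T]$. For $t\ge t_0\ge\tau$, let $w^{t_0}(t)$ be the right hand side of (\ref{volterra}) with the integral stopped at $t_0$. Then $\chi=w-w^{t_0}$ satisfies the boundary conditions, vanishes at $t_0$, and obeys $\partial_t\chi=L\chi-V\chi-Vw^{t_0}$.

By (\ref{hyp}), $\re L(ik)\le-ck^{2M}$. By Taylor's formula, $\|\chi\|_-\le\|\partial_y^M\chi\|_{L^2}$. Hence
\begin{equation}\label{energy}
\frac12\frac{\ds}{\ds t}\int|\chi|^2\ds y\le-c\|\chi\|_-^2+\Lambda\|\chi\|_-\|w^{t_0}\|_- .
\end{equation}
On any time interval starting at $t_0$, the $L^2$ norm of $N$ is therefore at most $C\Lambda$ times that of
\[
\|w^{t_0}(t)\|_-\le\varphi(t)+\Lambda\int_\tau^{t_0}K(t-t')N(t')\,\ds t' .
\]

Now divide the time after $\tau$ into blocks $I_0,I_1,\dots$ of length $\Delta\ge1$, and let $N_j$ be the $L^2$ norm of $N$ on $I_j$. To estimate $N_j$ we choose $t_0\in I_{j-1}$ (or $t_0=\tau$ if $j=0$), and measure the last integral in $L^2$ from $t_0$ to the end of $I_j$. A block $I_i$ with $i\le j-3$ contributes at most $C\Delta^{-1/n}(j-i)^{-\beta}N_i$. By the Cauchy-Schwarz inequality, the squared contribution of the two remaining blocks is at most
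\[
C\int_{t'\in I_{j-2}\cup I_{j-1},\ t'<t_0}(1+t_0-t')^{-1/n}N(t')^2\,\ds t' .
\]
The average of this over $t_0\in I_{j-1}$ is at most $C\Delta^{-1/n}(N_{j-2}^2+N_{j-1}^2)$, and we choose $t_0$ so that the average is not exceeded. With $u_j=\varphi_1+\varphi_2(1+j)^{-\mu}$ we obtain
\[
N_j\le C\Lambda\Delta^{1/2}u_j+C\Lambda^2\Delta^{-1/2n}\sum_{i<j}(1+j-i)^{-\beta}N_i .
\]
Since $\beta>1$ and $\mu\le\beta$, we have $\sum_{i\le j}(1+j-i)^{-\beta}u_i\le Cu_j$. If $\Delta$ is a large multiple of $\Lambda^{4n}$, induction on $j$ gives $N_j\le C\Lambda^Cu_j$. Finally, iterating (\ref{volterra}) once gives $N\le\varphi+\Lambda K*\varphi+\Lambda^2K*K*N$, where $K*K\le C(1+t)^{-\beta}$. The bound on the $N_j$ then yields the pointwise bound of the Lemma.

\subsection{The upper bound on the front position}

\subsubsection{A first estimate}

Fix $T\ge3$, and place a wall at $\xi=-\ell$ with $|X_0(T)|\le\ell\le2|X_0(T)|$. Let $y=\xi+\ell$ and $w=\theta(y)\psi$, where $\theta$ is a smooth cutoff that vanishes near $y=0$ and equals $1$ for $y\ge1$. Then
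\begin{equation}\label{duh}
w(t)=S(t)w(0)+\int_0^tS(t-t')f(t')\,\ds t',\qquad f=-Vw+E .
\end{equation}
The commutator $E=[\theta,L]\psi$ is supported in $0\le y\le1$. The derivatives of $\phi$ are bounded, so $\|E\|_+\le Ce^{-\ls\ell}\le CT^{-\beta}$.

We have $\|S(t)w(0)\|_-\lesssim(1+t)^{-\beta}$, where for $t\le1$ we use the smoothness of $w(0)$. By (\ref{apriori}), $\Lambda\lesssim1$. The Lemma thus gives
\begin{equation}\label{rough}
\|w(t)\|_-+\|f(t)\|_+\lesssim(1+t)^{-\beta},\qquad0\le t\le T .
\end{equation}
Taking $t=T$ and using (\ref{apriori}) behind the wall, we find
\begin{equation}\label{Frough}
|F(\xi,T)|\lesssim T^{-\beta}e^{-\ls|\xi-X_0(T)|}.
\end{equation}

\subsubsection{The sum rule and the amplitude}

By (\ref{Frough}) there is a $\nu_0>0$ such that
\[
{\cal H}(\nu,s)=\int e^{-\nu\xi}\psi(\xi,0)\,\ds\xi-\int_0^\infty\!\ds t\,e^{-st}\int e^{-\nu\xi}F(\xi,t)\,\ds\xi
\]
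is analytic in $|\nu|\le\nu_0$ and continuous in $s\ge0$. For small $s>0$, the equation $L(\nu)=s$ has $r$ distinct small roots with positive real part, $\nu_i(s)=\varrho_is^{1/n}+O(s^{2/n})$. For these, $\int e^{-\nu_i\xi}\psi\,\ds\xi$ stays bounded by (\ref{apriori}). Multiplying (\ref{psi}) by $e^{-st-\nu_i\xi}$ and integrating, we obtain the sum rule (cf.\ \cite{bbd})
\begin{equation}\label{sum}
{\cal H}(\nu_i(s),s)=0,\qquad i=1,\dots,r .
\end{equation}
Let $s\downarrow0$. By Hurwitz's theorem, ${\cal H}(\nu,0)$ vanishes at least to order $r$ at $\nu=0$. Hence for every monic polynomial $P$ of degree $r$ the number
\begin{equation}\label{m}
m=\int P(\xi)\psi(\xi,0)\,\ds\xi-\int_0^\infty\!\ds t\int P(\xi)F(\xi,t)\,\ds\xi
\end{equation}
is the same. We call $A=C_*m$ the amplitude of the solution.

It follows that for $T^{1/2}\le\tau\le T$
\begin{equation}\label{moment}
\langle h^\dagger,w(0)\rangle+\int_0^\tau\langle h^\dagger,f\rangle\,\ds t=m+O(T^{-\kappa}).
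\end{equation}
To see this, replace $\theta h^\dagger$ by the polynomial part of $h^\dagger$, taken on the whole line. In the region $y<(\ln T)/(2n\ls)$ we have $|\psi|+|F|\le CT^{-\beta}e^{\ls y}$, so the error there is $\lesssim T^{-1/2n}$. Outside this region the two functions differ by $O(T^{-\kappa})$. The term $E$ contributes $O(T^{-1/n})$. By (\ref{Frough}), the times after $\tau$ contribute $\lesssim\tau^{-1/n}$ to (\ref{m}).

For $T/2\le\tau\le t\le T$ we can now write
\begin{equation}\label{local}
\begin{gathered}
w(t)=At^{-\beta}h+\rho(t)+\int_\tau^tS(t-t')f(t')\,\ds t',\\
\|\rho(t)\|_-\lesssim T^{-\beta}\left[T^{-\kappa}+(1+t-\tau)^{-1/n}\right].
\end{gathered}
\end{equation}
Indeed, by (\ref{K2}) and (\ref{moment}), the initial condition and the times $t'<T^{1/2}$ in (\ref{duh}) produce $At^{-\beta}h+O(T^{-\beta-\kappa})$. By (\ref{rough}), the times $T^{1/2}<t'<T/4$ contribute $\lesssim T^{-\beta-1/2n}$, and the times $T/4<t'<\tau$ contribute $\lesssim T^{-\beta}(1+t-\tau)^{-1/n}$.

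\subsubsection{Removal of the logarithms}

Take $\ell=|X_0(T)|$, and define $Q(T)=T^\beta\|w(T)\|_-$ and $\bar Q=2+\sup_{3\le t\le T}Q(t)$. For $T\ge6$, the walls belonging to times in $[T/2,T]$ lie a bounded distance apart. On this interval therefore
\[
|\phi|\le C\min\{1,\ \bar Q\,(1+y)^be^{-\ls y}\},\qquad\mbox{so that}\qquad\Lambda\le C(\ln\bar Q)^{2b+1}.
\]
Apply the Lemma to (\ref{local}) with $\tau=T/2$, $\mu=1/n$, $\varphi_1=CT^{-\beta}$ and $\varphi_2\lesssim T^{-\beta}$. This gives $Q(T)\le C(\ln\bar Q)^C$. Since $\bar Q$ is nondecreasing in $T$, also $\bar Q\le C(\ln\bar Q)^C$, and so $\bar Q$ is bounded. In particular, (\ref{Frough}) holds with a constant in place of the power of $\ln T$.

\subsection{The lower bound}

We now know that $\|f\|_+\le CT^{-\beta}$ on $[T/2,T]$. Inserting this and (\ref{K3}) into (\ref{local}) gives
\[
|T^\beta w(y,T)-Ah(y)|\le C(1+y)^{p-\kappa}+CT^{-\kappa}(1+y)^b .
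\]
We have thus proved the following.

\result{Result 1}{Assume (\ref{hyp}), and let $\eta=\xi-X_0(t)$. For every steep initial condition,
\begin{gather}
|\phi|\le C(1+\eta)^be^{-\ls\eta}\qquad(\eta\ge0,\ t\ge3),\label{upper}\\
\limsup_{t\to\infty}\left|t^\beta\psi(X_0(t)+\eta,t)-A\eta^p\right|\le C\eta^{p-\kappa}\qquad(\eta\ge1).\label{lower}
\end{gather}
Consequently, if $m\ne0$, then for every sufficiently small level $\epsilon>0$
\begin{equation}\label{delay}
\sup\{x:|\phi(x,t)|\ge\epsilon\}=v^*t-\frac{n+1}{n\ls}\ln t+O(1).
\end{equation}}

It remains to show that $m\neq0$ is generic. The integral in (\ref{m}) converges uniformly on bounded sets of steep data, and solutions depend continuously on the data for finite times. So $m$ is continuous, and the condition $m\ne0$ is open.

Next, let $\phi_1$ be smooth and compactly supported, with $\hat\phi_1=\int e^{-ik^*x}\phi_1\ds x\neq0$. Add $\delta e^{-\ls d}\phi_1(x-d)$ to a given steep initial condition, where $0<\delta\le1$ and $d\ge1$. The bounds (\ref{apriori}) are uniform in $\delta$ and $d$. By (\ref{K3}),
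\[
\|S(t)w(0)\|_-\lesssim(1+\delta d^{\,r-\kappa})(1+t)^{-1-\kappa}.
\]
The Lemma gives the same bound for $\|w(t)\|_-$, and hence for $\int|\xi|^r|F(\xi,T)|\ds\xi$ at $t=T$. With $P=\xi^r$ in (\ref{m}) we get
\begin{equation}
m=\delta d^{\,r}e^{-iq^*d}\hat\phi_1+O(1+\delta d^{\,r-\kappa}).
\end{equation}

This has two consequences. Taking $\delta=d^{-1/2}$ and $d$ large, we see that any steep initial condition acquires $m\neq0$ under a compactly supported perturbation which is arbitrarily small in the sup norm with weight $1+e^{\ls x}$. Taking $\delta=1$ and starting from $\phi=0$, we see that {\em every sufficiently small nonzero multiple of $\phi_1$ has $m\neq0$}. Here we use that a translation or a constant phase multiplies $m$ by a nonzero factor.

\section{Power law convergence of position and phase}

\subsection{The relaxation law for incoherent fronts}

A chaotic front has no fixed profile, so its position must be read off from an integral. For $r=1$ we use the total nonlinear loss
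\[
J(t)=\int F\,\ds\xi=g\,e^{i\Omega^*t}\int e^{-ik^*\xi}|\phi|^2\phi\,\ds\xi ,
\]
whose integrand is concentrated in the front region. Shifting a profile by $X$ and multiplying it by $e^{-i\Theta}$ multiplies $J$ by $\exp[\ls X-i(q^*X+\Theta)]$. Thus $\ln J$ gives a meaning to the left hand side of (\ref{old}) for a front of any shape. For general $r$ we use the moment of order $r-1$ about the front position, and we form the time average
\[
\bar J(T)=\int_0^\infty\!\ds t\,(1-e^{-t/T})\int(\xi-X_0(T))^{r-1}F(\xi,t)\,\ds\xi .
\]

To evaluate it, put ${\cal H}_T=e^{\nu X_0(T)}{\cal H}$ and
\[
Z(\nu)={\cal H}_T(\nu,1/T)-{\cal H}_T(\nu,0)=\int_0^\infty\!\ds t\,(1-e^{-t/T})\int e^{-\nu(\xi-X_0(T))}F\,\ds\xi .
\]
We may assume $\beta\nu_0/\ls\le1/2n$. The sharp form of (\ref{Frough}) then gives, for $|\nu|\le\nu_0$,
\[
|Z(\nu)|\le C\int_0^\infty\min(1,t/T)\,t^{-\beta}\max(t/T,T/t)^{1/2n}\,\ds t\le CT^{-1/n}.
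\]

By (\ref{sum}), the divided difference of $Z+{\cal H}_T(\cdot,0)$ at the $r$ points $\nu_i(1/T)$ is zero. These points are $O(T^{-1/n})$, so the divided difference of $Z$ equals
\[
\frac{Z^{(r-1)}(0)}{(r-1)!}+O(T^{-2/n})=\frac{(-1)^{r-1}\bar J(T)}{(r-1)!}+O(T^{-2/n}).
\]
On the other hand ${\cal H}_T(\nu,0)=e^{\nu X_0(T)}[(-\nu)^rm/r!+O(\nu^{r+1})]$. The divided differences of $\nu^r$ and $\nu^{r+1}$ are $\sum_i\nu_i$ and $\sum_{i\le j}\nu_i\nu_j$, and the higher powers contribute $\lesssim T^{-3/n}$. Collecting terms, we arrive at

\result{Result 2}{Assume (\ref{hyp}). For every steep initial condition,
\begin{equation}\label{mean}
\bar J(T)=\frac mr\left[\frac{\sigma_1}{T^{1/n}}-\frac{(n+1)\,\sigma_2}{n\ls}\,\frac{\ln T}{T^{2/n}}\right]+O(T^{-2/n}).
\end{equation}}

The initial condition and the nonlinearity enter the bracket nowhere: they affect only the prefactor $m$ and the remainder.

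To compare with (\ref{old}), let $r=1$ and $m\ne0$, and define $Y(t)$ by
\begin{equation}\label{Y}
J(t)=J_0\,t^{-\beta}\left[1+Y(t)\,t^{-1/n}\right],\qquad J_0=-\frac{m\sigma_1}{\Gamma(-1/n)}=D\,p!\,A .
\end{equation}
Since $\int_0^\infty(1-e^{-t/T})t^{-1-a}\ds t=-\Gamma(-a)T^{-a}$ for $0<a<1$, Eq.~(\ref{mean}) becomes
\begin{equation}\label{Ymean}
\int_1^\infty(1-e^{-t/T})\,\frac{Y(t)}{t^{1+2/n}}\,\ds t=\frac{\beta\,\Gamma(-1/n)}{\ls D^{1/n}}\,\frac{\ln T}{T^{2/n}}+O(T^{-2/n}).
\end{equation}
For $n=2$ this reads
\begin{equation}\label{logmean}
\frac1{\ln T}\int_1^\infty\frac{1-e^{-t/T}}{t/T}\,Y(t)\,\frac{\ds t}t=-\frac{3\sqrt\pi}{\ls\sqrt D}+O\!\left(\frac1{\ln T}\right).
\end{equation}
The weight in this integral has total mass $\ln T+O(1)$. So however strongly $Y$ fluctuates, its mean on a logarithmic time scale exists and is the complex coefficient in (\ref{old}). No ergodic property of the front has been used.

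\subsection{Convergence of the front profile}

In the rest of this section we assume that $m\ne0$ and
\begin{equation}\label{mono}
|{\rm Im}\,g|\le\sqrt3\,\re g .
\end{equation}
The map $z\mapsto g|z|^2z$ is then monotone (cf.\ \cite{oy}), because the quadratic form of its derivative is at least $(2\re g-|g|)|z|^2\ge0$. For two solutions we can therefore write $F-F'=\tilde V(\psi-\psi')$, with $\re\tilde V\ge0$ and $|\tilde V|\le C(|V|+|V'|)$. The Lemma thus applies to differences.

Equation (\ref{psi}) is invariant under $\psi(\xi,t)\mapsto\alpha\psi(\xi-\ln|\alpha|/\ls,t)$ for complex $\alpha\neq0$. In particular $W_T(\eta,u)=T^\beta\psi(X_0(T)+\eta,T+u)$ is a solution. For $T\le T'\le2T$, we compare $W_T$ and $W_{T'}$ on $-T^{1/2}\le u\le0$, with a common wall at $\eta=X_0(T)$. Both satisfy (\ref{local}), with the same term $Ah$ up to $O(T^{-1/2})$. After the rescaling, $E$ is $O(T^{-\beta})$, and so are both solutions behind the wall. The Lemma gives
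\[
|W_T(\eta,0)-W_{T'}(\eta,0)|\le CT^{-\kappa}(1+|\eta|)^b .
\]
Summing over dyadic times, we obtain a limit $\Psi$ with
\begin{equation}\label{conv}
|t^\beta\psi(X_0(t)+\eta,t)-\Psi(\eta)|\le Ct^{-\kappa}(1+|\eta|)^b .
\end{equation}

It follows that $W_T(\eta,u)\to\Psi(\eta)$ locally uniformly in $(\eta,u)$, so $\Psi$ is a stationary solution of (\ref{psi}). The function $e^{-\ls\eta}\Psi$ is bounded, and so are its derivatives by the equation. For $\eta\to+\infty$, $L\Psi$ decays exponentially, so $\Psi$ is a polynomial up to exponentially decaying terms. By (\ref{lower}) its leading term is $A\eta^p$. The symmetry then gives, for each $\alpha\neq0$, a stationary solution $\Psi_\alpha\sim\alpha\xi^p$.

For any wall, $w_\alpha=\theta\Psi_\alpha$ and its source $f_\alpha$, defined as in (\ref{duh}), satisfy
\begin{equation}\label{stat}
w_\alpha=\alpha h+\int_0^\infty S(u)f_\alpha\,\ds u .
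\end{equation}
Indeed, $w_\alpha$ minus the integral solves $Lw=0$ with the boundary conditions. By (\ref{K3}) it behaves as $\alpha y^p$, and the only such solution is $\alpha h$ (Appendix A).

Suppose that two stationary solutions, both $O(e^{\ls\xi})$, behave as $\alpha\xi^p$. By (\ref{stat}), their difference obeys (\ref{volterra}) with $\|w^0\|_-\le Ce^{-\ls\ell}+C_\ell(1+t-\tau)^{-1/n}$. Apply the Lemma, and let first $\tau\to-\infty$ and then $\ell\to\infty$. This shows that the two solutions coincide. Hence the front profile
\[
\Phi(\eta)=e^{ik^*\eta}\Psi_1(\eta)\sim\eta^pe^{ik^*\eta}
\]
does not depend on the initial condition.

\subsection{The relaxation law for coherent fronts}

When $r=1$, the same method gives the next order. The details are in Appendix B. The outcome is that there are constants $c_1,c_2$ such that, with $\alpha(t)=At^{-\beta}[1+t^{-1/n}(c_1\ln t+c_2)]$,
\begin{equation}\label{second}
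|\psi-\Psi_{\alpha(t)}|\le Ct^{-\beta-1/n-\kappa}(1+|\eta|)^b,\qquad Y(t)=c_1\ln t+c_2+O(t^{-\kappa}).
\end{equation}
The constants follow from (\ref{Ymean}). For $n=2$, a nonzero $c_1$ would produce a term $T^{-1}\ln^2T$. So $c_1=0$, and $c_2$ is given by (\ref{logmean}). For $n=3$, the left hand side of (\ref{Ymean}) is $-c_1\Gamma(-2/3)T^{-2/3}\ln T+O(T^{-2/3})$, which fixes $c_1$. Defining $X$ and $\Theta$ by $\ls X-i(q^*X+\Theta)=\ln\alpha(t)$, we obtain

\result{Result 3}{Assume (\ref{hyp}) and (\ref{mono}). There is a unique bounded solution $e^{-i\Omega^*t}\Phi(\xi)$ of (\ref{eq}) with $\Phi\sim\xi^pe^{ik^*\xi}$ as $\xi\to\infty$. For every steep initial condition with $m\ne0$,
\[
\phi(x,t)=e^{-i\Omega^*t-i\Theta(t)}\,\Phi(x-v^*t-X(t))+O(t^{-\kappa}),
\]
uniformly on each half-line $x-v^*t-X(t)\ge-C$, where $\ls X-i(q^*X+\Theta)=-\beta\ln t+\ln A$. If $r=1$, the error is reduced to $O(t^{-1/n-\kappa})$ by taking instead
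\begin{align}
\ls X-i(q^*X+\Theta)&=-\frac32\ln t+\ln A-\frac{3\sqrt\pi}{\ls\sqrt{Dt}}&&(n=2),\label{n2}\\
\ls X-i(q^*X+\Theta)&=-\frac43\ln t+\ln A-\frac{8\,\Gamma(2/3)}{3\ls\,\Gamma(1/3)}\,\frac{\ln t}{(Dt)^{1/3}}+\frac{c_2}{t^{1/3}}&&(n=3).\label{n3}
\end{align}
The constant $c_2$ in (\ref{n3}) may depend on the initial condition.}

\section{Application to three pattern forming equations}

\subsection{The Extended Fisher-Kolmogorov equation}

The EFK equation is
\[
\partial_tu=\partial_x^2u-\gamma\partial_x^4u+u-u^3 .
\]
For $0<\gamma<1/12$ one has $q^*=\Omega^*=0$ and $\re L(ik)=-Dk^2-\gamma k^4$, with $D=\sqrt{1-12\gamma}$. So (\ref{n2}) holds in this whole range.

At $\gamma=1/12$, direct substitution gives
\[
\ls=\sqrt2,\qquad v^*=\frac{4\sqrt2}3,\qquad L(\nu)=\frac{\sqrt2}3\,\nu^3-\frac1{12}\,\nu^4 .
\]
Thus (\ref{hyp}) holds with $n=3$, $r=1$ and $p=2$. Real steep data with $m\ne0$ converge to $\pm\Phi$, where $\Phi\sim\xi^2e^{-\sqrt2\xi}$, and the front is located at
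\begin{equation}
\frac{4\sqrt2}3\,t-\frac{2\sqrt2}3\ln t+x_0-\frac{4\,\Gamma(2/3)}{3\,\Gamma(1/3)}\left(\frac3{\sqrt2}\right)^{1/3}\frac{\ln t}{t^{1/3}}+\frac{x_1}{t^{1/3}}+O(t^{-1/3-\kappa}),
\end{equation}
with constants $x_0$ and $x_1$.

Every other order is realized within the class (\ref{eq}) as well. For even $n$ one may take $L=-(-1)^{n/2}\nu^n$, and for odd $n$ one may take $L=\pm\nu^n-(-1)^{(n+1)/2}\nu^{n+1}$.

\subsection{The cubic Complex Ginzburg-Landau equation}

For $\partial_t\phi=\phi+(1+ic')\partial_x^2\phi-(1-ic'')|\phi|^2\phi$ with real $c',c''$, one has $L=(1+ic')\nu^2$ and $\ls=(1+c'^2)^{-1/2}$. Results 1 and 2 hold for all $c'$ and $c''$. In particular (\ref{logmean}) holds in the regimes where chaotic fronts are observed \cite{storm}. For $|c''|\le\sqrt3$ the pointwise law (\ref{n2}) holds too.

\subsection{The Swift-Hohenberg equation}\label{pair}

In the Swift-Hohenberg equation, and in the EFK equation for $\gamma>1/12$, the saddle point has $q^*\ne0$ \cite{review}. The field is real, so $-\overline{k^*}$ is a second saddle point. The even quartic $\re L(ik-iq^*)$ is then a negative multiple of $(k^2-q^{*2})^2$, and $n=2$. Moreover $\Omega^*\neq0$. Otherwise $L(\nu-iq^*)$ would be a multiple of $(\nu^2+q^{*2})^2$, whereas its cubic coefficient is a nonzero multiple of $\ls$.

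Results 1 and 2 extend to this case with two changes in the proof. First, for (\ref{energy}) we write $-\re L(ik)=|\Pi(ik)|^2$, where $\Pi$ has degree $M$ and no zeros in the open right half plane. Integrating from the wall gives $\|\chi\|_-\le C\|\Pi(\partial_y)\chi\|_{L^2}$, which is all that was needed.

Second, the resolvent in Appendix A has another branch point, at $s=2i\Omega^*\neq0$. The analysis near $s=0$ is unchanged, and the new point is its mirror image, since $e^{iq^*(y-z)-i\Omega^*t}S(t;y,z)$ is real. In (\ref{local}) it adds the term $e^{2i\Omega^*t-2iq^*\xi}\,t^{-\beta}\,\overline{Ah}$, and (\ref{lower}) acquires the corresponding term. The leading edge of the real field thus becomes $2\,\re[Ae^{iq^*\xi-i\Omega^*t}]\,\eta\,e^{-\ls\eta}$. Choosing $\eta$ at a crest gives (\ref{delay}). The sum rule is not affected, so (\ref{mean}) and (\ref{logmean}) hold as they stand.

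\section{Conclusion}

We have obtained two kinds of results. First, the lag of a pulled front is $(1+1/n)\ln t/\ls$, where $n$ is the order of the saddle point. The familiar coefficient $3/2$ is the first member of a series, and the second member, $4/3$, occurs in the EFK equation. Second, the next correction is fixed by the dispersion relation, through (\ref{mean}), whether or not the front is coherent. For $n=2$ this proves the prediction of \cite{esvs} as a time average in general, and pointwise for a single saddle point under (\ref{mono}).

We have proved the pointwise form of the second correction only for $r=1$. For the exceptional data with $m=0$ we do not determine the actual delay. The state far behind the front plays no role in the argument, and we make no claim about it.

\appendix

\section{Derivation of Eqs.~(\ref{K2}) and (\ref{K3})}

The operator $L$ with the wall conditions is associated with a sectorial form on $H^M_0$. Sobolev's inequality, applied to $L$ and to its adjoint, bounds the kernel of $S(t)$ by $Ct^{-1/2M}$ for $t\le1$. It also bounds the kernel of $(s-L)^{-4}$ by $C|s|^{-4+1/2M}$ for large imaginary $s$.

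For $\re s\ge0$ and $s\ne0$, the polynomial $s-L(\nu)$ has no imaginary zeros, by (\ref{hyp}). It has $M$ zeros in each half plane, as one sees by taking $s$ large. Write
\[
s-L(\nu)=c_0\prod_{i=1}^M(\nu+\nu_i^-)\prod_{i=1}^M(\nu_i^+-\nu),\qquad\re\nu_i^\pm>0 .
\]
Let $G_\pm$ be the convolution, on the half-line, of the $M$ functions $e^{-\nu_i^\pm y}$. Inverting the two factors in turn gives the Wiener-Hopf formula for the resolvent kernel,
\begin{equation}\label{WH}
R(s;y,z)=\frac1{c_0}\int_0^{\min(y,z)}G_-(y-u)\,G_+(z-u)\,\ds u .
\end{equation}
We invert the Laplace transform along the imaginary axis, using a smooth cutoff near $s=0$. Away from $s=0$, the kernel $\partial_s^3R$ is integrable uniformly in $y$ and $z$, so this part contributes $O(t^{-3})$.

Near $s=0$, $r$ of the $\nu_i^+$ and $p$ of the $\nu_i^-$ are small and analytic in $\zeta=s^{1/n}$. The convolution of the remaining exponentials is analytic in $s$ and decays exponentially in $y$, uniformly in $s$. (It is a delta function if none remain.) The small $\nu_i^+$ contribute to $G_+$ the convolution factor
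\begin{equation}\label{simplex}
z^{r-1}\int\exp\Big(-z\sum_{i\le r}\vartheta_i\nu_i^+\Big)\ds\vartheta=\frac{z^{r-1}}{(r-1)!}-\sigma_1\zeta\,\frac{z^r}{r!}+O(\zeta^2),
\end{equation}
where the integral runs over the simplex $\vartheta_i\ge0$, $\sum\vartheta_i=1$. The small $\nu_i^-$ give the same expression with $p$ in place of $r$. The coefficient $\sigma_1$ is the same, because the $n$ solutions of $D\varrho^n=1$ add up to zero.

By (\ref{simplex}), each $\zeta$-derivative of $R$ is bounded by a polynomial in $y,z$ when $\re s\ge0$. Expand $R=\sum_jR_j\zeta^j$ up to $j=3n$. The remainder has three bounded $s$-derivatives and contributes $O(t^{-3})$. The term $\zeta^j$ contributes $t^{-1-j/n}/\Gamma(-j/n)+O(t^{-3})$. This gives an expansion of the form (\ref{K2}), provided $b$ is large enough.

To find $R_1$, let $H_\pm(y)=\int_0^yG_\pm|_{\zeta=0}$. Then $G_\pm=H_\pm'-\sigma_1\zeta H_\pm+O(\zeta^2)$. At first order in $\zeta$ the integrand of (\ref{WH}) is a total derivative, and
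\[
R_1=-\frac{\sigma_1}{c_0}H_-(y)H_+(z).
\]
Up to exponentially decaying terms, $H_-$ and $H_+$ are polynomials with leading terms $y^p/(p!\,\pi_-)$ and $z^r/(r!\,\pi_+)$. Here $\pi_\pm$ is the product of the nonzero $\nu^\pm_i$ at $s=0$, and $c_0\pi_-\pi_+=(-1)^{r+1}D$. Normalizing $H_-$ and $H_+$ gives $h$, $h^\dagger$ and the stated value of $C_*$.

If $w$ is polynomially bounded and solves $Lw=0$ with the wall conditions, then $\prod_i(\partial_y+\nu_i^-)w$, taken at $s=0$, is a polynomial of degree less than $r$. So $w$ is a combination of $h$ and its first $r-1$ primitives, which grow as $y^p,\dots,y^{n-1}$. For $n=3$ and $r=1$, $R_2(\cdot,z)$ is such a solution. For $n=2$ we have $S_2=0$, since $1/\Gamma(-1)=0$. Thus
\begin{equation}\label{S2}
\mbox{for $r=1$, the range of $S_2$ consists of multiples of $h$.}
\end{equation}

Finally, a small root $\nu$ of $L(\nu)=s$ satisfies $0\le\re L(\nu)\le-c|{\rm Im}\,\nu|^{2M}+C|\re\nu|$, whence $|\re\nu|\ge c|\zeta|^{2M}$. The $\zeta$-derivative of (\ref{simplex}) is therefore at most $Cz^r\exp(-cz|\zeta|^{2M})$. Its integral along the contour is at most $C(1+z)^{r-1/2M}$. One integration by parts in the inversion integral now gives
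\[
|S(t;y,z)|\le Ct^{-1}(1+y)^{p+1}(1+z)^{r-1/2M},\qquad t\ge1,
\]
and likewise with $(y,p)$ and $(z,r)$ interchanged. A geometric mean with the bound $Ct^{-\beta}(1+y)^b(1+z)^b$, giving small weight to the latter, yields (\ref{K3}).

\section{Derivation of Eq.~(\ref{second})}

Let $r=1$. Fix a large $T$, and take $\ell=2|X_0(T)|$ and $\tau=T/2$. We call a function of $t\in[\tau,T]$ negligible if its norm $\|\cdot\|_-$ is at most $CT^{-\beta-\kappa}(1+t-\tau)^{-1/n}$. The commutators $E$ of $\psi$ and of all $\Psi_\alpha$ are $O(T^{-2\beta})$. Their effect is negligible, and we omit them. Then
\[
f_\alpha=-\theta\,\alpha\,F_1(\xi-\ln|\alpha|/\ls),
\]
where $F_1=L\Psi_1$ and its derivatives decay exponentially in both directions.

Put $\alpha_0(t)=At^{-\beta}$ for $1\le t\le T$. The front $\Psi_{\alpha_0(t)}$ is at least $|X_0(T)|-C$ ahead of the wall, and $h^\dagger$ is linear up to exponentially small terms. Hence
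\[
\langle h^\dagger,f_{\alpha_0(t)}\rangle=j(t)+\tilde\jmath(t),\qquad j(t)=t^{-\beta}(j_0+j_1\ln t),
\]
with $|j_0|+|j_1|\lesssim1$ and $|\tilde\jmath|+t|\partial_t\tilde\jmath|\le Ct^{-\beta}T^{-\kappa}$. Subtract from $f_{\alpha_0}$ a fixed test function times $\tilde\jmath$, so that the result $\bar f$ satisfies $\langle h^\dagger,\bar f\rangle=j$ exactly. Note that $\|\bar f\|_++t\|\partial_t\bar f\|_+\lesssim t^{-\beta}$.

Let $\alpha(t)$ be a trial function on $[\tau,T]$ with
\begin{equation}\label{trial}
|\alpha-\alpha_0|+T|\partial_t(\alpha-\alpha_0)|\le CT^{-\beta-\kappa}.
\end{equation}
Define $e=f-\bar f$ for $t<\tau$, and $e=f_{\alpha(t)}-\bar f$ for $t\ge\tau$. By (\ref{conv}) and (\ref{trial}), $\|e(t)\|_+\lesssim t^{-\beta-\kappa}$ on $[1,T]$, and $\|\partial_te\|_+\lesssim T^{-\beta-1-\kappa}$ on $[\tau,T]$. Subtracting (\ref{stat}) from (\ref{duh}), we see that $w-w_{\alpha(t)}$ obeys (\ref{volterra}) with potential $\tilde V$ and
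\[
w^0=S(t)w(0)+\int_0^1S(t-t')f\,\ds t'+{\cal I}[e]+{\cal I}[\bar f]-\alpha(t)h,
\]
where
\[
{\cal I}[e](t)=\int_1^tS(t-t')e(t')\,\ds t'-\int_0^\infty S(u)e(t)\,\ds u .
\]

We first evaluate
\[
{\cal I}[e]=\int_1^\tau S(t-t')e(t')\,\ds t'+\int_\tau^tS(t-t')[e(t')-e(t)]\,\ds t'-\int_{t-\tau}^\infty S(u)e(t)\,\ds u .
\]
The last two terms are negligible, and so is the part $t'>\tau/2$ of the first. For $t'<\tau/2$, Eq.~(\ref{K2}) gives $\|S(t-t')-S(t)\|\le C(t'T^{-\beta-1}+T^{-\beta-2/n})$. Up to negligible terms, therefore, the first three terms of $w^0$ add up to
\[
S(t)\Big[w(0)+\int_0^1f\,\ds t'+\int_1^\tau(f-\bar f)\,\ds t'\Big].
\]
This does not involve the trial function, and it can be expanded with (\ref{K2}) and (\ref{S2}).

Next we write
\[
{\cal I}[\bar f]=\int_1^tS(t-t')[\bar f(t')-\bar f(t)]\,\ds t'-\int_{t-1}^\infty S(u)\bar f(t)\,\ds u,
\]
and split $S(u)=C_*u^{-\beta}h\langle h^\dagger,\cdot\rangle+S'(u)$, where $\|S'(u)\|\le Cu^{-\beta}\min(1,u^{-1/n})$. The part with $S'$ equals $t^{-\beta-1/n}S_2\int_1^{\tau/2}\bar f\,\ds t'$, with an error $\lesssim T^{-\beta-2/n}$. The other part is $C_*h$ times the Hadamard finite part of $\int_1^t(t-t')^{-\beta}j(t')\,\ds t'$.

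In this integral, subtract $t^{-\beta}$ from $(t-t')^{-\beta}$. The difference times $j$ is integrable at $t'=0$, so the lower limit may be moved to $0$ at a cost $\lesssim T^{-\beta-1}$. The substitution $t'=tu$ then shows that the finite part is
\[
t^{-\beta}\int_1^\infty j\,\ds t'+t^{-\beta-1/n}(j_2\ln t+j_3),\qquad|j_2|+|j_3|\lesssim1,
\]
up to that error.

Altogether, $w^0=[\alpha_T(t)-\alpha(t)]\,h$ up to negligible terms, where
\[
\alpha_T(t)=t^{-\beta}\left[B_0+t^{-1/n}(B_1\ln t+B_2)\right].
\]
The $B_i$ depend on $T$ but not on the trial function. We have $|B_1|+|B_2|\lesssim1$, and $B_0=A+O(T^{-\kappa})$ by (\ref{moment}). So $\alpha=\alpha_T$ satisfies (\ref{trial}), and with this choice $w^0$ is negligible. The Lemma gives
\[
\|w(t)-w_{\alpha_T(t)}\|_-\le CT^{-\beta-1/n-\kappa},\qquad3T/4\le t\le T .
\]
Since $\int F_1\,\ds\xi=\int L\Psi_1\,\ds\xi=D\,p!$, it follows that $J(t)=D\,p!\,\alpha_T(t)+O(T^{-\beta-1/n-\kappa})$ on the same interval.

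The function $J(t)$ does not depend on $T$. For $T\le T'\le8T/7$, the functions $\alpha_T$ and $\alpha_{T'}$ therefore agree to this accuracy on $[6T/7,T]$. Now $1$, $u^{-1/n}$ and $u^{-1/n}\ln u$ are linearly independent on $[6/7,1]$. Hence between $T$ and $T'$, $B_0$ changes by $O(T^{-1/n-\kappa})$, and $B_1$ and $B_2$ change by $O(T^{-\kappa})$. Summing over a geometric sequence of times shows that the $B_i$ converge at these rates. We call their limits $A$, $Ac_1$ and $Ac_2$. Taking $t=T$ gives (\ref{second}).

\end{document}
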